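# A local proof of the Kottwitz conjecture for odd unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertoloni Meli and Nguyen proved the Kottwitz conjecture for unramified odd unitary similitude groups over $\mathbb Q_p$ by comparing trace formulas for Shimura and Igusa varieties. We give a short local proof, valid for every quadratic extension of $p$-adic fields. We recover the Weil group action from the dimension formula of Hansen–Kaletha–Weinstein, which ignores that action, by applying the formula to a larger unitary group as well.

## 1. Introduction

Let $E/F$ be a quadratic extension of $p$-adic fields with conjugation $c$. Let $n$ be odd and $G=\mathrm{GU}_n(E/F)$. Fix $\ell\ne p$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. Class field theory sends uniformizers to geometric Frobenius elements, and $|\cdot|$ is the norm character of $E^\times$ or $W_E$.

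Let $\mu$ be a minuscule cocharacter of $G$ and let $b\in B(G,-\mu)$ be basic. The local Shimura variety $(\mathcal M_K)_K$ has dimension $d=\langle2\rho_G,\mu\rangle$, which is even because $n$ is odd. For an irreducible representation $\rho$ of $J_b(F)$, put
$$\mathrm{Mant}(\rho)=\sum_{i,j}(-1)^{i+j}\varinjlim_K\mathrm{Ext}^j_{J_b(F)}\big(H^i_c(\mathcal M_K,\overline{\mathbb Q}_\ell),\rho\big)(-d).$$

**Theorem A.** *Let $\psi$ be a supercuspidal parameter of $G$ and let $\rho\in\Pi_\psi(J_b)$. Then, in the Grothendieck group of $G(F)\times W_E$,*
$$\mathrm{Mant}(\rho)=\sum_{\pi\in\Pi_\psi(G)}\pi\boxtimes\Big(\mathrm{Hom}_{S_\psi}\big(\iota(\rho)\otimes\iota(\pi)^\vee,\ r_{-\mu}\circ\psi\big)\otimes|\cdot|^{-d/2}\Big).$$

Here $S_\psi$ is the centralizer of $\psi$, and $\iota$ is the endoscopic labelling of the packets, recalled in §6.

Suppose $F=\mathbb Q_p$, $E$ is unramified and $\mu$ is of PEL type. Then $E$ is the reflex field and $(\mathcal M_K)$ is the Rapoport–Zink tower [SW, §24.3]. In this case Theorem A is the main theorem of [BMN]. There the Hom carries the subscript $\overline{\mathcal S}_\psi=S_\psi/Z(\widehat G)^\Gamma$, since $Z(\widehat G)^\Gamma$ acts on both arguments by the same character.

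### Previous results

Hansen, Kaletha and Weinstein [HKW] proved the formula for general groups with the $W_E$-action forgotten, up to a non-elliptic error. The difficulty in Theorem A is therefore the Weil action. One must find which representations of $W_E$ occur, and which member of the packet each is paired with. The previous approaches that I know are all global.

* Bertoloni Meli and Nguyen [BMN] use stabilized trace formulas for Shimura and Igusa varieties, Mantovan's formula, an endoscopic averaging formula and two globalization arguments. They also need the endoscopic character identities and the global multiplicity formula for $\mathrm{GU}_n$.
* Bertoloni Meli, Hamann and Nguyen [BMHN] start from [BMN]. They deduce that Fargues–Scholze parameters agree with the classical ones, and extend the formula to all $\mu$.
* Peng [Pe] proves this agreement for unramified unitary and orthogonal groups, with $p>2$ and $F/\mathbb Q_p$ unramified. He combines [FS] and [HKW] with globalization, uniformization and the Langlands–Kottwitz method. For unitary groups he obtains the Kottwitz conjecture up to a relabelling of the packet, which is trivial under a further hypothesis on Shimura varieties.
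* Daniels, van Hoften, Kim and Zhang [DHKZ] prove the agreement of parameters over all $p$-adic fields, using Igusa stacks.

### What is new

The proof below uses no Shimura variety, Igusa variety, globalization or global trace formula. It assumes no comparison between Fargues–Scholze and classical parameters for unitary groups. It gives the exact labelling for all $p$ and all $E/F$. To my knowledge this is new when $F\neq\mathbb Q_p$ or $E/F$ is ramified.

The inputs are stated in §2. They are the classical local Langlands correspondence and the general theorems of [FS] and [HKW]. These are substantial results, and the classical correspondence itself has a global proof. None of them relates the Weil action for a unitary group to its classical parameters.

### The idea

Let $\pi$ be a representation of $\mathrm U_n$ with supercuspidal parameter $\bigoplus\varphi_j$, and let $T$ be the standard Hecke operator. Fix $i$ and put $m=\dim\varphi_i$. Replacing $\varphi_i$ by $\varphi_i\boxtimes S_3$ gives a discrete series representation $\delta$ of $\mathrm U_{n+2m}$ with $\pi$ in its Jacquet module.

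By [HKW], a certain multiplicity is $m$ in $T\pi$ but $3m$ in $T\delta$. So $T$ does not commute with the Jacquet functor. We compute the obstruction in terms of the $W_E$-cohomology of twists of $\varphi_i^\vee\otimes T\pi$. Its non-vanishing forces $\varphi_i$ to occur in $T\pi$, paired with the correct member of the packet.

## 2. Inputs

We say that an irreducible representation *occurs* in a complex if it is a subquotient of a cohomology group. Brackets $[\ \cdot\ ]$ denote Euler characteristics. $\mathrm{Ind}$ and $\mathrm{Jac}$ denote normalized parabolic induction and restriction.

For odd $N$ there are two hermitian spaces $V_N^\pm$ of dimension $N$. They differ by scaling the form, so they have the same quasi-split unitary group $\mathrm U_N$. We index them so that adding a hyperbolic plane preserves the sign.

**(I) Packets** ([Mok, Thm. 2.5.1], [KMSW, Thm. 1.6.1]). A parameter of $\mathrm U_N$ is determined by its restriction to $W_E\times\mathrm{SL}_2$, which is conjugate self-dual [GGP, Thm. 8.1]. A discrete parameter is a sum $\varphi=\bigoplus_{j=1}^t\varphi_j$ of distinct irreducible conjugate-orthogonal representations. Its centralizer is $S_\varphi=\{\pm1\}^t$, and we write $\chi_j$ for the $j$-th projection.

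The characters $\varepsilon$ of $S_\varphi$ label the packet: $\pi(\varphi,\varepsilon)$ is a discrete series representation of $\mathrm U(V_N^{\varepsilon(-1)})$. Its central character is determined by $\det\varphi$. Exchanging $V_N^+$ and $V_N^-$ multiplies labels by $\det$.

As in [BMN], we use the geometric normalization, so $\pi(\varphi,\varepsilon)$ is the contragredient of the representation with that label in [KMSW]. Like [BMN], we take this classification as given; it is needed to state Theorem A.

**(II) Reducibility** ([Mœ], [MR, §3.4]). Let $\varphi$ be a supercuspidal parameter of $\mathrm U_n$, that is, discrete and trivial on $\mathrm{SL}_2$. Then $\pi=\pi(\varphi,\varepsilon)$ is supercuspidal.

Fix $i$, let $m=\dim\varphi_i$, and let $\tau$ be the supercuspidal representation of $\mathrm{GL}_m(E)$ with parameter $\varphi_i$. With $S_3$ the three-dimensional irreducible representation of $\mathrm{SL}_2$, put
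$$\sigma_\pm=\tau|\det|^{\pm1}\boxtimes\pi,\qquad \varphi^+=(\varphi_i\boxtimes S_3)\oplus\bigoplus_{j\ne i}\varphi_j,\qquad\delta=\pi(\varphi^+,\varepsilon).$$
There is an irreducible non-tempered representation $\lambda$ of $\mathrm U_{n+2m}$ and exact sequences
$$0\to\delta\to\mathrm{Ind}\,\sigma_+\to\lambda\to0,\qquad0\to\lambda\to\mathrm{Ind}\,\sigma_-\to\delta\to0.\tag{1}$$
Moreover $\mathrm{Jac}\,\delta=\sigma_+$ and $\mathrm{Jac}\,\lambda=\sigma_-$.

**(III) Hecke operators** ([FS]). Let $H$ be a reductive group split by $E$. We regard representations of its basic inner forms as sheaves on $\mathrm{Bun}_H$, extended by zero.

(a) A representation $r$ of $\widehat H$ gives a Hecke operator $T_r$ with values in $W_E$-equivariant sheaves. It preserves compact objects and admissible objects, also with integral coefficients [FS, IX.2]. Thus if $\pi$ has finite length, the stalks of $T_r\pi$ are bounded with cohomology of finite length.

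(b) Perfect complexes on the stack of $\overline{\mathbb Q}_\ell$-parameters act on sheaves on $\mathrm{Bun}_H$. The $W_E$-equivariant vector bundle attached to $r$ acts as $T_r$. A function on this stack acts on an irreducible $\pi$ by its value at a semisimple parameter $\varphi^{\rm FS}_\pi$ [FS, IX.4, X.1]. These constructions are compatible with products. For tori and for $\mathrm{GL}_m$ they give the usual semisimplified correspondence [FS, IX.6, IX.7.4].

(c) Let $\varphi$ be a supercuspidal parameter of $\mathrm U_n$. Sheaves with Fargues–Scholze parameter $\varphi$ vanish on non-basic strata. The compact ones are finite sums of shifts of irreducible supercuspidal representations. The characters $\chi$ of $S_\varphi$ act on this category by equivalences $\mathrm{Act}_\chi$, compatibly with multiplication, and [FS, X.2]
$$T_r\pi=\bigoplus_\chi\mathrm{Act}_\chi(\pi)\boxtimes\mathrm{Hom}_{S_\varphi}(\chi,r\circ\varphi).\tag{2}$$

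Signs are fixed as follows. For $\mathrm{GL}_m$, the stalk of $T_{\rm std}A$ at a bundle integrates $A$ over its subsheaves of colength one, and $T_{{\rm std}^\vee}$ integrates over oversheaves. So the Lubin–Tate tower realizes the dual of the parameter [HT], in agreement with the $r_{-\mu}$ in Theorem A.

For unitary groups, we write $T$ for $T_{\rm std}$ followed by restriction to the basic locus.

**(IV) Dimensions** ([HKW, Thm. 1.0.2]). For a discrete parameter $\varphi=\bigoplus\varphi_j$ of $\mathrm U_N$, after forgetting $W_E$,
$$[T\pi(\varphi,\varepsilon)]=\sum_j(\dim\varphi_j)\,\pi(\varphi,\varepsilon\chi_j)+\mathrm{err}.\tag{3}$$
The error is non-elliptic, hence a rational combination of representations induced from proper parabolic subgroups [HKW, App. C].

The theorem in [HKW] is stated for the $*$-extension from the basic locus, and (3) is its contragredient. Its hypothesis, the refined local Langlands correspondence, holds here by (I) and [Kal].

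We also use the following consequence of (III)(b), which is essentially due to Koshikawa [Ko].

**Lemma 1.** *Let $\pi$ be irreducible, and let $U$ be an irreducible representation of $W_E$ not occurring in $r\circ\varphi_\pi^{\rm FS}$. Then some element of $\overline{\mathbb Q}_\ell[W_E]$ acts as $1$ on $U$ and as $0$ on $T_r\pi$.*

*Proof.* By Jacobson density, choose $w$ in the group algebra acting as $1$ on $U$ and as $0$ on $r\circ\varphi_\pi^{\rm FS}$. On the vector bundle attached to $r$, the endomorphism $w$ satisfies its characteristic polynomial. The non-leading coefficients vanish at $\varphi_\pi^{\rm FS}$, so they kill $\pi$. Hence $w^{\dim r}$ kills $T_r\pi$. ∎

## 3. Hecke operators and Jacquet modules

### Hermitian bundles

Let $X$ be the relative Fargues–Fontaine curve of $E$. It is an étale double cover of the curve of $F$, with involution $c$. Let $\mathrm{Div}^1$ be the space of degree one divisors on $X$. Such a divisor $y$ is disjoint from $cy$.

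For a vector bundle put $\mathcal E^\dagger=c^*\mathcal E^\vee$. The stack $\mathrm{Bun}_{\mathrm U_N}$ classifies bundles of rank $N$ with a hermitian isomorphism $\mathcal E\cong\mathcal E^\dagger$. If $\mathcal F\subset\mathcal E$ is an isotropic subbundle, then $\mathcal E/\mathcal F^\perp=\mathcal F^\dagger$. We call the hermitian bundle $\mathcal F^\perp/\mathcal F$ its *reduction*.

Call a bundle *étale* if it is fibrewise semistable of slope $0$. Étale bundles are equivalent to $E$-local systems and are closed under extensions [FS, II.2]. The basic locus of $\mathrm{Bun}_{\mathrm U_N}$ is the étale locus
$$\mathcal B_N=B\mathrm U(V_N^+)\sqcup B\mathrm U(V_N^-).$$

Write $\mathcal F\subset_y\mathcal F'$ if $\mathcal F'/\mathcal F$ is a line bundle on $y$. For hermitian bundles, write $\mathcal E\nearrow_y\mathcal E'$ for an isometry away from $y\sqcup cy$ which near $y$ is an inclusion $\mathcal E\subset_y\mathcal E'$. Near $cy$ it is then the dual modification.

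Given $\mathcal E$, such a modification is a line in the fibre $\mathcal E_y$. Given $\mathcal E'$, it is a hyperplane in $\mathcal E'_y$. The operator $T$ is pull–push from $\mathcal E$ to $(\mathcal E',y)$, normalized by $[N-1](\frac{N-1}2)$.

We work over a geometric point $x$ of $\mathrm{Div}^1$. Setting $y=x$ gives an operator $T_x$, which is $T$ with the Weil action forgotten.

### Coefficients

To have excision available, we compute with lattices. Let $O$ be the ring of integers in a sufficiently large finite extension of $\mathbb Q_\ell$, and put $D(Y)=\varprojlim_sD_{\text{ét}}(Y,O/\ell^s)$. "Pushforward" always means $f_!$. Base change, the projection formula and excision hold by [Sch] and, for maps of stacks, [GHW]. We omit pullbacks from the notation.

For a $p$-adic reductive group $H$ and $A\in D(BH)$, put
$$A_{\mathbb Q}=\overline{\mathbb Q}_\ell\otimes_O\varinjlim_KR\Gamma(K,A).$$
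This is a complex of smooth representations. The functor $A\mapsto A_{\mathbb Q}$ commutes with $\mathrm{Ind}$ and $\mathrm{Jac}$. Indeed, over $O$ both are exact and have left adjoints [DHKM, Cor. 1.3], so they commute with derived limits.

A *lattice* in a representation is a finitely generated admissible $O$-form. Lattices pass to subquotients and are preserved by $\mathrm{Ind}$ and $\mathrm{Jac}$ [DHKM, Cors. 1.4, 1.5]. The representations $\tau$ and $\pi$ in (II) are supercuspidal with central characters of finite order, so they have lattices [Vi, II.4]. Hence so do all terms of (1).

Any two lattices in a representation are commensurable. So for an exact $O$-linear functor $\Phi$, the complex $\Phi(A)_{\mathbb Q}$ does not depend on the lattice $A$, and the sequences (1) give exact triangles. We therefore do not distinguish representations from lattices in the notation. For Hecke operators this recovers the operators with $\overline{\mathbb Q}_\ell$-coefficients, because they preserve admissible objects, and admissible objects are $\ell$-adically complete.

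### The basic triangle

Let $N=n+2m$ and $\mathcal L=B\mathrm{GL}_m(E)\times\mathcal B_n$. Let $\mathcal P$ classify pairs $(\mathcal E,\mathcal A)$, where $\mathcal E\in\mathcal B_N$ and $\mathcal A\subset\mathcal E$ is an étale isotropic subbundle of rank $m$. Its two components are classifying stacks of parabolic subgroups. It maps to $\mathcal B_N$ by $\mathcal E$, and to $\mathcal L$ by $(\mathcal A,\mathcal A^\perp/\mathcal A)$. Pull–push through $\mathcal P$ in the two directions gives $\mathrm{Ind}$ and $\mathrm{Jac}$, up to half-integral powers of $|\det|$ on $\mathrm{GL}_m(E)$.

Let $\mathcal P^{-1}$ classify pairs $(\mathcal E,\mathcal F)$, where $\mathcal E\in\mathcal B_N$ and $\mathcal F\subset\mathcal E$ is an isotropic subbundle of rank $m$ and degree $-1$ with étale reduction. For $A\in D(\mathcal B_N)$, let $C(A)$ be the pushforward of $A$ along
$$\mathcal P^{-1}\to\mathrm{Bun}_{\mathrm{GL}_m}\times\mathcal B_n,\qquad(\mathcal E,\mathcal F)\mapsto(\mathcal F,\mathcal F^\perp/\mathcal F).$$
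Let $H_x$ be pull–push from $\mathcal F$ to $\mathcal A'$ through the stack of inclusions $\mathcal F\subset_x\mathcal A'$ with $\mathcal A'$ étale. Define
$$\Phi(A)=(H_x\boxtimes1)\,C(A)\in D(\mathcal L),$$
with the same normalizing shift and twists as $\mathrm{Jac}\circ T_x$.

The next lemma is an elementary case of the filtration of Hecke operators in the theory of geometric Eisenstein series [BG], [Ha].

**Lemma 2.** *There is an exact triangle*
$$\Phi(A)\to\mathrm{Jac}\,T_xA\to(1\boxtimes T_x)\,\mathrm{Jac}\,A.$$

*Proof.* Up to normalization, $\mathrm{Jac}\,T_xA$ is the pushforward of $A$ from the stack of data $\mathcal E\nearrow_x\mathcal E'\supset\mathcal A'$, with $\mathcal E\in\mathcal B_N$ and $(\mathcal E',\mathcal A')\in\mathcal P$. Let $\eta$ be the linear form on $\mathcal E'_x$, defined up to a scalar, that gives the modification.

On the open part where $\eta|_{\mathcal A'}\ne0$, the sheaf $\mathcal F=\mathcal A'\cap\mathcal E$ satisfies $\mathcal F\subset_x\mathcal A'$. It is a subbundle of $\mathcal E$ with the same reduction as $\mathcal A'\subset\mathcal E'$. Conversely, take $(\mathcal E,\mathcal F)\in\mathcal P^{-1}$ and $\mathcal F\subset_x\mathcal A'$ with $\mathcal A'$ étale. The inclusion gives a line in $\mathcal F_x\subset\mathcal E_x$, and hence a modification $\mathcal E'$. This is étale, being an extension of étale bundles. So the open part contributes $\Phi(A)$.

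Now consider the closed part, where $\eta|_{\mathcal A'}=0$. Suppose $\eta$ vanished on $\mathcal A'^\perp$ at some geometric point. The pole allowed at $cx$ would then lie along $\mathcal A'$, and the saturation of $\mathcal A'$ in $\mathcal E$ would have degree $1$. This is impossible because $\mathcal E$ is étale.

It follows that $\mathcal A'$ is also a subbundle of $\mathcal E$, and that its two reductions satisfy $\mathcal E_0\nearrow_x\mathcal E_0'$. Given $(\mathcal E,\mathcal A')\in\mathcal P$ and this modification of $\mathcal E_0$, the choices of $\mathcal E'$ are the lifts of a line in $(\mathcal A'^\perp/\mathcal A')_x$ to $\mathcal A'^\perp_x$. They form an affine space of dimension $m$. Its cohomology $O(-m)[-2m]$ changes the normalization for $N$ into that for $n$. So the closed part contributes the third term. ∎

## 4. The key proposition

**Proposition 3.** *Let $\varphi=\bigoplus\varphi_j$ be a supercuspidal parameter of $\mathrm U_n$. For all $\varepsilon$ and $i$, there is $a\in\frac12\mathbb Z$ such that $\pi(\varphi,\varepsilon\chi_i)\boxtimes\varphi_i|\cdot|^a$ occurs in $T\pi(\varphi,\varepsilon)$.*

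We use the notation of (II), and put $\pi'=\pi(\varphi,\varepsilon\chi_i)$. Call $B\in D(\mathcal L)$ *negligible* if no $\tau'\boxtimes\pi'$ with $\tau'$ supercuspidal occurs in $B_{\mathbb Q}$. This property is stable under shifts, twists by powers of $|\det|$, and cones. Objects induced from a proper parabolic subgroup of either factor are negligible.

**Lemma 4.** *Suppose that no $\pi'\boxtimes\varphi_i|\cdot|^a$ with $a\in\frac12\mathbb Z$ occurs in $T\pi$. Then $\Phi(\mathrm{Ind}\,\sigma_\pm)$ is negligible.*

*Proof of Proposition 3, assuming Lemma 4.* Suppose the conclusion fails, so that Lemma 4 applies. Let $\tau'$ be supercuspidal and apply $\Phi$ to the two sequences (1). Then $\tau'\boxtimes\pi'$ occurs in $H^j(\Phi(\delta)_{\mathbb Q})$ if and only if it occurs in $H^{j-1}(\Phi(\lambda)_{\mathbb Q})$, if and only if it occurs in $H^{j-2}(\Phi(\delta)_{\mathbb Q})$. By Lemma 2 and (III)(a), $\Phi(\delta)_{\mathbb Q}$ is bounded. Hence $\Phi(\delta)$ is negligible.

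Define $\sigma'_\pm,\delta',\lambda'$ by applying (II) to $\pi'$, so that $\delta'=\pi(\varphi^+,\varepsilon\chi_i)$. For a virtual representation $\Pi$, put
$$e(\Pi)=[\mathrm{Jac}\,\Pi:\sigma'_+]-[\mathrm{Jac}\,\Pi:\sigma'_-].$$
Then $e(\delta')=1$ and $e(\lambda')=-1$. By uniqueness of cuspidal support, $e$ vanishes on all other irreducible representations.

The functional $e$ also vanishes on every representation induced from an irreducible representation of a proper Levi subgroup. Indeed, $\mathrm{GL}_m(E)\times\mathrm U_n$ is a maximal Levi subgroup. So such a representation either contains neither $\delta'$ nor $\lambda'$, or has class $\delta'+\lambda'$.

Formula (3) for $\varphi^+$ therefore gives
$$e([T\delta])=\dim(\varphi_i\boxtimes S_3)=3m.$$
On the other hand, Lemma 2 gives
$$[\mathrm{Jac}\,T\delta]=[\Phi(\delta)_{\mathbb Q}]+\tau|\det|\boxtimes[T\pi].$$
Since $\Phi(\delta)$ is negligible, $e([T\delta])$ is the multiplicity of the supercuspidal representation $\pi'$ in $[T\pi]$. By (3) for $\varphi$, this multiplicity is $m$. Thus $3m=m$, a contradiction. ∎

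## 5. Proof of Lemma 4

We filter $C(\mathrm{Ind}\,\sigma_\pm)$ by excision and show that each piece makes a negligible contribution to $\Phi$. Step 1 is Boyer's trick [Bo]. The stack in Steps 2 and 3 describes the constant term of an Eisenstein series in the lowest nontrivial degree. Its open stratum is the simplest Zastava space; compare [HHS].

For a parabolic subgroup $Q$, we write $\bar Q$ for its Levi quotient.

### Step 1. Unstable $\mathcal F$

Since $\mathcal F$ has degree $-1$ and lies in an étale bundle, it is fibrewise isomorphic to $\mathcal O^j\oplus\mathcal O(-\frac1{m-j})$ for some $0\le j<m$.

Consider a stratum with $j>0$. The Harder–Narasimhan filtration gives an étale subbundle $\mathcal F_1\subset\mathcal F$ of rank $j$. Every sheaf on this stratum of $\mathrm{Bun}_{\mathrm{GL}_m}\times\mathcal B_n$ is pulled back along $\mathcal F\mapsto(\mathcal F_1,\mathcal F/\mathcal F_1)$ [FS, V.2].

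An inclusion $\mathcal F\subset_x\mathcal A'$ amounts to an étale extension $\mathcal F_1\to\mathcal A'\to\bar{\mathcal A}'$ together with a stable $\bar{\mathcal F}\subset_x\bar{\mathcal A}'$. The choice of extension is a base change of $BQ\to B\bar Q$ for a proper parabolic $Q\subset\mathrm{GL}_m(E)$, and our sheaf does not depend on this choice. By base change, its pushforward to $BQ\times\mathcal B_n$ is inflated from $\bar Q$. So the contribution to $\Phi$ is parabolically induced, hence negligible.

From now on $\mathcal F$ is stable, of slope $-1/m$. Let $\mathcal Z$ classify triples $(\mathcal E,\mathcal A,\mathcal F)$ with $(\mathcal E,\mathcal A)\in\mathcal P$, $(\mathcal E,\mathcal F)\in\mathcal P^{-1}$ and $\mathcal F$ stable. Put
$$\mathcal E_0=\mathcal A^\perp/\mathcal A,\qquad\mathcal E_0'=\mathcal F^\perp/\mathcal F.$$
By base change, the remaining part of $C(\mathrm{Ind}\,\sigma_\pm)$ is the pull–push through $\mathcal Z$, from $(\mathcal A,\mathcal E_0)$ to $(\mathcal F,\mathcal E_0')$, of $\sigma=\tau|\det|^s\boxtimes\pi$ for some $s\in\frac12\mathbb Z$.

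We stratify $\mathcal Z$ using the map
$$u:\mathcal F\to\mathcal E/\mathcal A^\perp=\mathcal A^\dagger.$$
Suppose $u$ has generic rank $m-k<m$ at a geometric point. Its image is a quotient of $\mathcal F$, so has degree at least $-(m-k)/m>-1$. It is also a subsheaf of an étale bundle, so its slopes are at most $0$. Hence the image is étale. Its annihilator is an étale subbundle $\mathcal A_1\subset\mathcal A$ of rank $k$, the largest one orthogonal to $\mathcal F$.

Étale subbundles of $\mathcal A$ of a given rank form a profinite Grassmannian over $\mathcal Z$, and orthogonality to $\mathcal F$ is a closed condition on it. So the values of $k$ define locally closed strata $\mathcal Z_k$, on which $\mathcal A_1$ exists in families. The open stratum $\mathcal Z_0$ is the locus where $u$ is fibrewise injective.

### Step 2. The strata $\mathcal Z_k$ with $k>0$

Since $H^0(\mathcal F)=0$, the map of étale bundles $\mathcal A_1\to\mathcal E'_0$ is injective. So $\mathcal A_1$ is a nonzero étale isotropic subbundle of $\mathcal E'_0$. It defines a proper parabolic subgroup $Q\subset\mathrm U_n$. We show that the contribution of $\mathcal Z_k$ is induced from $Q$.

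Put $\mathcal E_1=\mathcal A_1^\perp/\mathcal A_1$, formed in $\mathcal E$. It contains $\mathcal F$ and $\bar{\mathcal A}=\mathcal A/\mathcal A_1$ as isotropic subbundles, and $\mathcal F\to\bar{\mathcal A}^\dagger$ is surjective. Let $\mathcal E_2$ be the reduction of $\mathcal F\subset\mathcal E_1$. Consider the forgetful maps
$$\mathcal Z_k\xrightarrow{\ f\ }\mathcal Y'\xrightarrow{\ g\ }\mathcal Y,$$
where

* $\mathcal Y$ records $(\mathcal E_1,\bar{\mathcal A},\mathcal F)$ and the étale extension $\mathcal A$ of $\bar{\mathcal A}$ by $\mathcal A_1$;
* $\mathcal Y'$ records in addition the étale hermitian bundle $\mathcal E'_0\supset\mathcal A_1$ with reduction $\mathcal E_2$.

The map $g$ is a base change of $BQ\to B\bar Q$, and $\sigma$ is pulled back from $\mathcal Y$. By base change and the projection formula, it suffices to prove that $f_!O$ is pulled back from $\mathcal Y$.

We compute the fibres of $f$. Fix $\mathcal A_1$ and $(\mathcal E_1,\bar{\mathcal A},\mathcal F)$. A point of $\mathcal Z_k$ above these data is a hermitian bundle $\mathcal E\supset\mathcal A_1$ with reduction $\mathcal E_1$, together with a lift of $\mathcal F$ to $\mathcal A_1^\perp$. Locally on the curve it is isomorphic to the split object $\mathcal A_1\oplus\mathcal E_1\oplus\mathcal A_1^\dagger$. So these points are the torsors under the automorphism sheaf $\mathcal N$ of the split object. This is an extension
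$$1\to\mathcal S\to\mathcal N\to\mathcal Hom(\mathcal E_1/\mathcal F,\mathcal A_1)\to1,$$
where $\mathcal S$ is the sheaf of skew-hermitian maps $\mathcal A_1^\dagger\to\mathcal A_1$.

In the same way, the pairs $(\mathcal A,\mathcal E_0')$ are the torsors under an extension
$$1\to\mathcal S\to\mathcal N'\to\mathcal Hom(\bar{\mathcal A}\oplus\mathcal E_2,\mathcal A_1)\to1.$$
The map $f$ is induced by a homomorphism $\mathcal N\to\mathcal N'$. It is the identity on $\mathcal S$, and on the quotients it is restriction along $\bar{\mathcal A}\oplus\mathcal E_2\to\mathcal E_1/\mathcal F$.

Since $\mathcal F\to\bar{\mathcal A}^\dagger$ is surjective, this last map is the inclusion of a subbundle, with quotient $\mathcal G=\mathcal F^\dagger/\bar{\mathcal A}$. Hence $\mathcal N\to\mathcal N'$ is surjective with kernel $\mathcal Hom(\mathcal G,\mathcal A_1)$. This kernel has negative slopes, because $\mathcal G$ is a quotient of the stable bundle $\mathcal F^\dagger$ of slope $1/m$.

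The pair $(\mathcal A,\mathcal E'_0)$ is étale, so it splits locally on the base. Thus $f$ is locally the projection from the Banach–Colmez space $H^1(X,\mathcal Hom(\mathcal G,\mathcal A_1))$. This is a cohomologically smooth group with trivial homology [FS, II.3.5, V.2.1]. Therefore $f_!O$ is invertible.

The unipotent radical of $Q$ has no nontrivial finite quotient, so it acts trivially on any invertible $O/\ell^s$-sheaf. Hence $f_!O$ descends along $g$, as required. The contribution of $\mathcal Z_k$ is thus induced from $Q$, and it remains so after applying $H_x\boxtimes1$.

### Step 3. The open stratum $\mathcal Z_0$

Here $\det u$ is a fibrewise nonzero section of a line bundle of degree one. It therefore defines a point $y\in\mathrm{Div}^1$, and $\mathcal F\subset_y\mathcal A^\dagger$.

**Claim.** *The stack $\mathcal Z_0$ is a $\mathbb G_m$-torsor over the stack of data*
$$\big(y,\quad\mathcal F\subset_y\mathcal A^\dagger,\quad\mathcal E_0\nearrow_y\mathcal E_0'\big)\tag{4}$$
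*with $\mathcal F$ stable and $\mathcal A,\mathcal E_0,\mathcal E_0'$ étale.*

Away from $y\sqcup cy$, the bundles $\mathcal A$ and $\mathcal F$ are in perfect duality. So there we have $\mathcal E_0=\mathcal A^\perp\cap\mathcal F^\perp=\mathcal E'_0$ and $\mathcal E=\mathcal A\oplus\mathcal E_0\oplus\mathcal F$. By Beauville–Laszlo gluing, $\mathcal E$ is determined by its completion at $y$, since the completion at $cy$ is the dual lattice.

Complete all bundles at $y$. The map $u^\dagger:\mathcal A\to\mathcal E/\mathcal F^\perp$ degenerates only at $cy$, so
$$\mathcal E=\mathcal A\oplus\mathcal F^\perp.$$
The natural map $\mathcal F^\perp\to\mathcal E'_0\oplus\mathcal A^\dagger$ is injective, and it is surjective onto each factor. The two projections have kernels $\mathcal F$ and $\mathcal F^\perp\cap\mathcal A^\perp\cong\mathcal E_0$. By Goursat's lemma, $\mathcal F^\perp$ is the fibre product of $\mathcal E'_0$ and $\mathcal A^\dagger$ along an isomorphism
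$$\alpha:\ \mathcal E_0'/\mathcal E_0\xrightarrow{\ \sim\ }\mathcal A^\dagger/\mathcal F.$$
In particular $\mathcal E_0\nearrow_y\mathcal E'_0$.

Conversely, given (4) and any such $\alpha$, these formulas define a hermitian bundle $\mathcal E$ with isotropic subbundles $\mathcal A,\mathcal F$ and reductions $\mathcal E_0,\mathcal E_0'$. It is étale, being an extension of $\mathcal A$, $\mathcal E_0$ and $\mathcal A^\dagger$. The isomorphisms $\alpha$ between two line bundles on $y$ form a $\mathbb G_m$-torsor. This proves the claim.

The pushforward of $O$ along a $\mathbb G_m$-torsor is an extension of $O(-1)[-2]$ by $O[-1]$. The stack (4) is the fibre product over $\mathrm{Div}^1$ of two Hecke correspondences: that of $T_{{\rm std}^\vee}$ for $\mathrm{GL}_m$, and that of $T$ for $\mathrm U_n$. Since $\tau$ is conjugate self-dual, the sheaf $\tau|\det|^s$ in the variable $\mathcal A$ is $\tau|\det|^{-s}$ in the variable $\mathcal A^\dagger$. Finally, pushforward of a $W_E$-equivariant sheaf along $\mathrm{Div}^1$ is $R\Gamma(W_E,-)$, because $\mathrm{Div}^1$ is proper and pullback from $BW_E$ is fully faithful [FS, IV.7.1].

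By the Künneth formula, the contribution of $\mathcal Z_0$ to $\Phi$ is therefore an extension of two complexes. Up to a shift and a power of $|\det|$, each has the form
$$R\Gamma\big(W_E,\ (R\boxtimes T\pi)\otimes|\cdot|^{a}\big),\qquad a\in\tfrac12\mathbb Z,\tag{5}$$
where
$$R=H_x\Big(T_{{\rm std}^\vee}\big(\tau|\det|^{-s}\big)\big|_{\text{stable locus}}\Big).$$
By (III)(a), $R$ and $T\pi$ are admissible, and their rational cohomology has finite length. By Lemma 1 for $\mathrm{GL}_m$, the only irreducible representation of $W_E$ that can occur in $R_{\mathbb Q}$ is $\varphi_i^\vee|\cdot|^s$.

An irreducible $\overline{\mathbb Q}_\ell$-representation of $W_E$ has no cohomology unless it is $1$ or $|\cdot|$. Suppose some $\tau'\boxtimes\pi'$ occurs rationally in (5). Then $\pi'\boxtimes U$ occurs in $T\pi$ for an irreducible $U$ such that $\varphi_i^\vee\otimes U$ has a half-integral power of $|\cdot|$ as a subquotient. This tensor product is semisimple, so $U$ is a half-integral twist of $\varphi_i$. That contradicts the hypothesis of the lemma. Hence (5) is negligible. ∎

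## 6. Proof of Theorem A

We first treat unitary groups. The passage from the standard representation to all $r$ by the spectral action follows [FS, X.2] and [BMHN].

**Theorem B.** *Let $\varphi$ be a supercuspidal parameter of $\mathrm U_n$ and let $\pi=\pi(\varphi,\varepsilon)$. Then $\varphi_\pi^{\rm FS}=\varphi$. For every algebraic representation $r$ of $\mathrm{GL}_n$, we have, with the $W_E$-action,*
$$[T_r\pi]=\sum_\chi\pi(\varphi,\varepsilon\chi)\boxtimes\mathrm{Hom}_{S_\varphi}(\chi,r\circ\varphi).$$

*Proof.* By Proposition 3 and Lemma 1, $\varphi^{\rm FS}_\pi|_{W_E}$ contains a twist $\varphi_i|\cdot|^{a_i}$ for each $i$. The $\varphi_i$ are distinct and unitary, so these twists are distinct. Their dimensions add up to $n$, so
$$\varphi^{\rm FS}_\pi|_{W_E}=\bigoplus_i\varphi_i|\cdot|^{a_i}.$$
This representation is conjugate self-dual, so it also contains $\varphi_i|\cdot|^{-a_i}$. Hence every $a_i$ is $0$, and $\varphi_\pi^{\rm FS}=\varphi$.

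Now (2) applies and gives $T\pi=\bigoplus_i\mathrm{Act}_{\chi_i}(\pi)\boxtimes\varphi_i$. Since $\mathrm{Act}_{\chi_i}$ is an equivalence, $\mathrm{Act}_{\chi_i}(\pi)$ is indecomposable, hence a shift of an irreducible representation. Proposition 3 identifies it:
$$\mathrm{Act}_{\chi_i}\,\pi(\varphi,\varepsilon)=\pi(\varphi,\varepsilon\chi_i)[d_i].$$
By (3), $d_i$ is even. This holds for every $\varepsilon$, and the $\chi_i$ generate the character group of $S_\varphi$. So $[\mathrm{Act}_\chi\pi(\varphi,\varepsilon)]=\pi(\varphi,\varepsilon\chi)$ for all $\chi$. Substituting in (2) gives the formula. ∎

### Packets for the similitude group

Let $Z=\mathrm{Res}_{E/F}\mathbb G_m$ and $\tilde G=\mathrm U_n\times Z$, and consider the multiplication map $\tilde G\to G$. For $g\in G(F)$, the $n$-th power of its similitude factor is the norm of $\det g$. As $n$ is odd, the similitude factor is itself a norm. So $\tilde G(F)\to G(F)$ is surjective, with compact kernel $E^1$. The same holds for the basic inner forms.

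Under the dual map, $\psi$ gives a supercuspidal parameter $\varphi$ of $\mathrm U_n$ and the parameter $\varphi_\omega$ of a character $\omega$ of $E^\times$. We have $\widehat G=\mathrm{GL}_n\times\mathbb G_m$, and the Galois involution multiplies the second coordinate by the determinant of the first. Hence, with $S_\varphi^1=\ker(\det|_{S_\varphi})$,
$$S_\psi=S^1_\varphi\times\mathbb G_m,\qquad S_\varphi=S_\varphi^1\times\{\pm1\}.$$
By definition [BMN, §2.3], $\Pi_\psi(J_b)$ consists of the representations that pull back to some $\pi(\varphi,\varepsilon)\boxtimes\omega$. The label $\iota$ of such a representation is $\varepsilon|_{S_\varphi^1}\boxtimes\kappa(b)$, where $\kappa$ is the Kottwitz invariant. The packet of $G$ is the case $b=1$.

### Conclusion

Over $E$, the map $\tilde G\to G=\mathrm{GL}_n\times\mathbb G_m$ is $(g,z_1,z_2)\mapsto(z_1g,z_1z_2)$. So $\mu=(\mu_0,k)$ lifts to $\tilde\mu=(\mu_0,\mu_Z)$ with $\mu_Z=(0,k)$. The basic element $\tilde b\in B(\tilde G,-\tilde\mu)$ maps to $b$. Let $\tilde\rho=\pi(\varphi,\varepsilon)\boxtimes\omega$ be the pullback of $\rho$.

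The two local Shimura data have the same flag variety. They also have the same admissible locus, since semistability depends only on the adjoint bundle. On this locus, the universal $G(F)$-torsor is the quotient by $E^1$ of the universal $\tilde G(F)$-torsor. Hence $\mathcal M_K=\tilde{\mathcal M}_{\tilde K}$, where $\tilde K$ is the preimage of $K$, compatibly with the group actions and the Weil descent data. Inflation along a surjection with compact kernel does not change Ext groups. So $\mathrm{Mant}(\rho)$ is the $E^1$-invariant part of $\mathrm{Mant}(\tilde\rho)$.

By [FS, IX.3] and [HKW, §6.4], the complex
$$\varinjlim_{\tilde K}R\mathrm{Hom}_{J_{\tilde b}(F)}\big(R\Gamma_c(\tilde{\mathcal M}_{\tilde K})[d](d/2),\ \tilde\rho\big)$$
is the stalk at the trivial bundle of $T_{r_{-\tilde\mu}}$ applied to the $*$-extension of $\tilde\rho$. By Theorem B and (III)(c), this extension equals the extension by zero.

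On the torus factor, the Hecke operator sends $\omega$ to $\omega\boxtimes\theta$, where $\theta=r_{-\mu_Z}\circ\varphi_\omega$. Since $d$ is even, Theorem B gives
$$\mathrm{Mant}(\tilde\rho)=\sum_{\varepsilon'(-1)=1}\big(\pi(\varphi,\varepsilon')\boxtimes\omega\big)\boxtimes\Big(\mathrm{Hom}_{S_\varphi}(\varepsilon\varepsilon',r_{-\mu_0}\circ\varphi)\otimes\theta\,|\cdot|^{-d/2}\Big).$$
The representations $\pi(\varphi,\varepsilon')\boxtimes\omega$ are trivial on $E^1$ and are exactly the members $\pi$ of $\Pi_\psi(G)$.

It remains to compare the Hom spaces. We have $r_{-\mu}\circ\psi=(r_{-\mu_0}\circ\varphi)\otimes\theta$. Since $\tilde b\in B(\tilde G,-\tilde\mu)$, the element $-1\in S_\varphi$ acts on $r_{-\mu_0}$ by $\varepsilon(-1)$. Likewise $\mathbb G_m\subset S_\psi$ acts on $r_{-\mu}$ by $\kappa(b)$. So both sides of
$$\mathrm{Hom}_{S_\varphi}(\varepsilon\varepsilon',r_{-\mu_0}\circ\varphi)\otimes\theta=\mathrm{Hom}_{S_\psi}\big(\iota(\rho)\otimes\iota(\pi)^\vee,r_{-\mu}\circ\psi\big)$$
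are the $\varepsilon\varepsilon'$-isotypic part of $r_{-\mu}\circ\psi$ under $S^1_\varphi$. This proves Theorem A. ∎
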